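\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newtheorem*{maintheorem}{Main Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\htop}{h_{\mathrm{top}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}

\title{Entropy rigidity for area-preserving\\ surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the $C^\infty$ area-preserving diffeomorphisms of closed oriented surfaces with positive topological entropy for which the area is a measure of maximal entropy. No hyperbolicity is assumed. They are exactly those which are smoothly conjugate to a pseudo-Anosov map outside a finite graph of saddle connections. There are none on the sphere, on the torus they are smoothly conjugate to linear automorphisms, and every surface of higher genus carries real-analytic examples. The proof uses homoclinic classes of measures, prime ends, and a uniform estimate for the parametrizations of invariant manifolds.
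\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{When the area maximizes the entropy}

Newhouse proved that every $C^\infty$ diffeomorphism of a closed manifold has a measure of maximal entropy (m.m.e.) \cite{Ne}. On surfaces, when the entropy is positive, Buzzi, Crovisier and Sarig proved that only finitely many of these measures are ergodic \cite{BCS}. A conservative diffeomorphism has a second natural measure, its area. The problem of deciding when the two coincide goes back to Katok's work on geodesic flows \cite{K82}. It has been solved for low-dimensional Anosov systems and for several classes of holomorphic maps.

Here we solve it for all smooth area-preserving surface diffeomorphisms with positive entropy. Nothing is assumed about hyperbolicity, ergodicity or the isotopy class, and the answer includes maps which are not Anosov.

Let $M$ be a closed connected oriented surface with a $C^\infty$ area form $\omega$, and let $m$ be the associated probability measure. A \emph{saddle} of an area-preserving diffeomorphism is a hyperbolic periodic point $q$. Its \emph{branches} are the components of $W^u(q)\setminus\{q\}$ and of $W^s(q)\setminus\{q\}$, for the intrinsic topology. A \emph{connection} is an unstable branch which is also a stable branch, of the same saddle or of another one.

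\begin{definition}
Let $S$ be a closed oriented surface, possibly disconnected, and let $P\subset S$ be finite. A \emph{flat structure} on $(S,P)$ is an atlas on $S\setminus P$ with changes of charts $v\mapsto\pm v+\mathrm{const}$, for which each point of $P$ is a cone point of angle $k\pi$, $k\ge1$. A homeomorphism of $(S,P)$ is \emph{pseudo-Anosov} with \emph{dilatation} $\lambda>1$ if its derivative in these charts is $\pm\diag(\lambda,\lambda^{-1})$.
\end{definition}

This includes the orientation-preserving hyperbolic automorphisms of the torus.

\begin{maintheorem}
Let $f$ be a $C^\infty$ diffeomorphism of $M$ which preserves $\omega$ and satisfies $\htop(f)>0$. The following are equivalent.
\begin{enumerate}
\item[(1)] $h(f,m)=\htop(f)$.
\item[(2)] There are a finite invariant graph $\Gamma\subset M$, possibly empty, whose vertices are saddles and whose edges are connections, a pseudo-Anosov map $\varphi$ of some $(S,P)$, and a $C^\infty$ diffeomorphism $M\setminus\Gamma\to S\setminus P$ which sends $f$ to $\varphi$ and $\omega$ to $dx\wedge dy$.
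\end{enumerate}
In this case the dilatation of $\varphi$ is $e^{\htop(f)}$. One can take for $\Gamma$ the closure of the union of all the connections of $f$, and then every vertex has valence at least two.
\end{maintheorem}

\subsection{Topological restrictions}

\begin{corollary}\label{c.low}
Let $f$ be a $C^\infty$ diffeomorphism preserving $\omega$, with $\htop(f)>0$.
\begin{enumerate}
\item[(1)] If $M$ is the sphere, then $h(f,m)<\htop(f)$.
\item[(2)] If $M$ is the torus, then $h(f,m)=\htop(f)$ if and only if $f$ is $C^\infty$ conjugate to a hyperbolic linear automorphism.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{c.isotopy}
Suppose $h(f,m)=\htop(f)>0$. Then $f$ has the smallest topological entropy in its isotopy class, and $e^{\htop(f)}$ is an algebraic integer. In particular $f$ is not isotopic to the identity, so it is not Hamiltonian.
\end{corollary}

\subsection{Examples in higher genus}

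The graph $\Gamma$ cannot be removed from the statement.

\begin{theorem}\label{t.examples}
Every closed oriented surface of genus at least two carries a real-analytic area-preserving diffeomorphism with positive entropy for which the area is Bernoulli and is the unique m.m.e.
\end{theorem}

These maps are obtained from a linear automorphism by blowing up fixed points, in the way used by Berger and Turaev \cite{BT}, and gluing the resulting circles in pairs.

\subsection{Questions}

Our hypothesis concerns the whole area. Two neighboring problems are not settled here.

\begin{question}
Suppose that one ergodic m.m.e. of a $C^\infty$ surface diffeomorphism with positive entropy is absolutely continuous. Is it carried by an open set on which the map is smoothly conjugate to a pseudo-Anosov map?
\end{question}

\begin{question}
Suppose that the geodesic flow of a closed surface has positive entropy and that the Liouville measure is a m.m.e. With no assumption on the curvature, must the metric be hyperbolic up to scale?
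\end{question}

\subsection{Previous rigidity results}

When $f$ is assumed to be Anosov, Corollary~\ref{c.low}(2) follows from the work of de la Llave, Marco and Moriy\'on \cite{Ll,MM}. For flows, entropy rigidity is known for negatively curved surfaces \cite{K82}, and for contact and then volume-preserving Anosov flows in dimension three \cite{Fo,DLVY}. A proof for negatively curved manifolds of higher dimension is given in the recent preprint \cite{OA}. All these results start from continuous transverse invariant foliations.

Without uniform hyperbolicity, the results we know of are holomorphic. An absolutely continuous m.m.e. characterizes the Latt\`es maps \cite{Zd,BD} and the Kummer automorphisms of complex surfaces \cite{CD,FT}. Their proofs rely on potential theory and normal families.

In the smooth category, every surface carries area-preserving Bernoulli diffeomorphisms \cite{K79}, and pseudo-Anosov maps have smooth area-preserving models \cite{GK}. These maps have non-hyperbolic periodic points, so by Corollary~\ref{c.hyp} below their area is not a m.m.e. The theory of \cite{BCS,SPR} describes the number and the statistical properties of the m.m.e.'s of a general surface diffeomorphism; see \cite{BLT} for an extension to higher dimension. It is our starting point. By itself it gives laminations defined on Cantor sets, and it allows folds and tangencies in their gaps.

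\subsection{Discussion of the techniques}

Write $h=\htop(f)$. The proof of (1)$\Rightarrow$(2) has four parts.
\begin{enumerate}
\item[(1)] The coding of \cite{BCS} shows that all periodic orbits homoclinically related to a component of $m$ have exponent $h$. Hence the linearizing parametrizations $\psi^u,\psi^s$ of the invariant manifolds of a reference saddle satisfy $|\omega(\dot\psi^u,\dot\psi^s)|=1$ at every transverse homoclinic point. This Liv\v{s}ic-type step is classical in the Anosov case.
\item[(2)] Every branch of every saddle either crosses such an invariant manifold or is a connection. The prime end arguments used here are adapted from Cartwright--Littlewood \cite{CL}, Mather \cite{Ma81}, Oliveira--Contreras \cite{OC}, and Koropecki--Le Calvez--Nassiri \cite{KLN}. The exponents $\kappa_l$ along a maximal chain of connections then satisfy $\sum 1/\kappa_l=1/h$. This forces the connections to form a finite graph $\Gamma$.
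\item[(3)] Away from $\Gamma$, all the derivatives of $\psi^u$ and $\psi^s$ are bounded. This is the main estimate. It plays the role of quasi-expansion for complex H\'enon maps \cite{BS}. We follow the largest parameter scale at which $\psi^u$ is regular, and show that if it is small then it grows exponentially along the orbit. The rescaling of derivatives is Yomdin's idea \cite{Yo} (see also \cite{Bu}), and the use of rectangles and Sard's lemma to confine curves comes from \cite{BCS}.
\item[(4)] The bounds of (3) and the identity of (1) give two transverse vector fields on $M\setminus\Gamma$, defined up to sign. They define the flat structure.
\end{enumerate}

\subsubsection*{Outline of the paper}
Section~\ref{s.classes} contains the first part, Sections~\ref{s.connections} and~\ref{s.chains} the second, Section~\ref{s.bounds} the third, and Section~\ref{s.flat} the fourth. Section~\ref{s.proofs} proves the statements of this introduction.

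\section{Homoclinic classes of the area}\label{s.classes}

In Sections~\ref{s.classes}--\ref{s.flat} we assume
$$h:=h(f,m)=\htop(f)>0,\qquad \lambda:=e^h .$$
This assumption passes to $f^{-1}$ and to the iterates of $f$. We replace $f$ by an iterate several times, changing $h$ and $\lambda$ accordingly, and come back to the original map in Section~\ref{s.proofs}. We embed $M$ in a Euclidean space in order to measure derivatives.

\subsection{Ergodic components and reference saddles}

Two ergodic hyperbolic measures are \emph{homoclinically related} if the unstable manifolds of each meet the stable manifolds of the other transversally, for sets of points of positive measure. We use the following facts from \cite[Main Theorem, Theorems 1 and 2, Corollaries 3.3 and 6.7]{BCS}.

\begin{theorem}[Buzzi--Crovisier--Sarig]\label{t.BCS}
A $C^\infty$ diffeomorphism of a closed surface with positive entropy has finitely many ergodic m.m.e.'s, and the supports of two of them intersect in a set of zero topological entropy. Let $\mu$ be one of them.
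\begin{enumerate}
\item[(a)] It is the product of a Bernoulli scheme and a cyclic permutation whose order is the period of its homoclinic class.
\item[(b)] Its support is the homoclinic class of any periodic orbit related to it.
\item[(c)] Every non-atomic ergodic hyperbolic measure on its support is related to it.
\end{enumerate}
\end{theorem}

Almost every ergodic component of $m$ is a m.m.e. So $m$ has finitely many components $\mu_1,\dots,\mu_N$, and they are absolutely continuous. After passing to an iterate they are mixing. Their supports $K_i$ cover $M$.

By Katok's theorem \cite[Theorem 2.12]{BCS}, $\mu_i$ is related to a horseshoe $\Lambda_i$. All but finitely many periodic points of a horseshoe are accumulated by the horseshoe along each of their four local branches \cite{NP}. Choose such a point $p_i\in\Lambda_i$. Pass to an iterate which fixes each $p_i$ with positive eigenvalues, and keep only the mixing piece of $\Lambda_i$ containing $p_i$. The class of $\mu_i$ has period one, so $p_i$ is still related to $\mu_i$ \cite[Proposition 2.17]{BCS}. Hence the set of transverse intersections
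$$\mathcal H_i:=W^u(p_i)\pitchfork W^s(p_i)$$
is dense in $K_i$.

\begin{lemma}\label{l.dense}
$W^u(p_i)$ and $W^s(p_i)$ are dense subsets of $K_i$. If $W^u(p_i)\pitchfork W^s(p_j)\neq\emptyset$, then $i=j$.
\end{lemma}
\begin{proof}
The unstable conditional measures of $\mu_i$ are equivalent to length \cite{LY}, so $W^u(x)\subset K_i$ for $\mu_i$-almost every $x$. The inclination lemma gives $W^u(p_i)\subset K_i$, and similarly $W^s(p_i)\subset K_i$. Both contain $\mathcal H_i$. If $W^u(p_i)\pitchfork W^s(p_j)\ne\emptyset$, then $W^u(p_j)\subset K_i$, so $K_j\subset K_i$. Theorem~\ref{t.BCS} gives $i=j$.
\end{proof}

\subsection{Bands and rectangles}

A \emph{stable band of index $i$} is a continuous family of disjoint compact arcs in the stable manifolds of $\Lambda_i$, indexed through holonomy by a non-empty open and closed subset of $\Lambda_i\cap W^u_{loc}(p_i)$. By \cite[Theorem 4.1]{BCS} it is a lamination with smooth leaves and Lipschitz holonomies, and its transverse Hausdorff dimension $d_i>0$ depends only on $i$. The manifold $W^s(p_i)$ accumulates on each leaf in the $C^1$ topology. Conversely, by the choice of $p_i$, every compact arc of $W^s(p_i)$ is $C^1$-approximated by bands from both sides.

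Fix an integer $r_0\ge2$ such that $1/r_0$ is smaller than every $d_i$, and smaller than the corresponding dimensions for $f^{-1}$.

\begin{lemma}\label{l.sard}
If a $C^{r_0}$ path $\gamma:[-1,1]\to M$ meets every leaf of a stable band of index $i$, then it meets $W^s(p_i)$ transversally at some $t\in(-1,1)$.
\end{lemma}
\begin{proof}
The set $\gamma(\{\dot\gamma=0\})$ has dimension at most $1/r_0$ by Sard's theorem \cite[3.4.3]{Fe}, and the projection along the leaves is Lipschitz. The rest of $\gamma$ is a countable union of regular arcs. By the dynamical Sard theorem \cite[Theorem 4.2]{BCS}, the leaves tangent to a regular $C^{r_0}$ arc form a set of transverse dimension at most $1/r_0$. So some leaf is met transversally at an interior parameter, and $W^s(p_i)$ accumulates on this leaf.
\end{proof}

A \emph{rectangle} is an open set $Q$ whose closure is a square in some $C^1$ chart, with horizontal sides in $W^u(p_i)$ and vertical sides in $W^s(p_i)$, for some $i$. Let $U_\varepsilon$ be the union of the rectangles of diameter less than $\varepsilon$.

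\begin{lemma}\label{l.rect}
(1) Let $E$ be a compact subset of a rectangle $Q$. There are two stable bands with the following property. Any arc in the unstable manifold of a saddle which meets $E$ and is not contained in $Q$ meets every leaf of one of them.

(2) For each $\varepsilon>0$, the set $U_\varepsilon$ contains the points $p_i$ and has full measure for every non-atomic ergodic hyperbolic measure.
\end{lemma}
\begin{proof}
(1) Unstable manifolds are injectively immersed, and two of them are disjoint or equal. So the arc can leave $Q$ only through a vertical side. Take bands which separate $E$ from these sides in $Q$.

(2) The claim on $p_i$ follows from its choice. Let $\nu$ be non-atomic, ergodic and hyperbolic. It is carried by some $K_i$, so it is related to $p_i$. We argue as in \cite[Proposition 2.19]{BCS}. In a small piece of a Pesin block, only countably many local stable or unstable manifolds are isolated on one side, and each has measure zero. So almost every point lies inside arbitrarily small quadrilaterals bounded by such manifolds. By the inclination lemma, the sides can be $C^1$-approximated by arcs of $W^u(p_i)$ and $W^s(p_i)$.
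\end{proof}

\subsection{The homoclinic identity}

Let $\kappa(q)$ denote the positive Lyapunov exponent of a saddle $q$.

\begin{lemma}\label{l.exponent}
If a saddle $q$ is related to some $\mu_i$, then $\kappa(q)=h$.
\end{lemma}
\begin{proof}
By \cite[Theorem 3.1]{BCS}, there are an irreducible countable Markov shift and a H\"older semi-conjugacy $\pi$ to $f$ with the following properties. It preserves entropy, $\mu_i$ has a lift $\hat\mu$, the orbit of $q$ has a periodic lift, and $\phi:=-\log\|Df|_{E^u}\|\circ\pi$ is bounded and H\"older.

The measure $\hat\mu$ is an equilibrium measure for the potential $0$, with pressure $h$. By Pesin's formula and Ruelle's inequality it is also an equilibrium measure for $\phi$, with pressure $0$. By \cite{BuS}, an equilibrium measure of a bounded H\"older potential is the product of an eigenfunction and an eigenmeasure of the transfer operator. So it has the Gibbs property on the cylinders which begin and end with a fixed symbol $a$. Thus, when $x_0=x_n=a$,
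$$e^{-nh}\asymp\hat\mu[x_0\dots x_n]\asymp e^{S_n\phi(x)},$$
where $S_n\phi$ is the Birkhoff sum and the constants depend only on $a$. Take for $x$ the lift of $q$, and let $n\to\infty$ along multiples of its period.
\end{proof}

In particular $p_i$ has eigenvalues $\lambda^{\pm1}$. Choose smooth regular parametrizations $\psi_i^u,\psi_i^s:\R\to M$ of its invariant manifolds such that
$$f\psi_i^u(\tau)=\psi_i^u(\lambda\tau),\qquad f\psi_i^s(\tau)=\psi_i^s(\tau/\lambda),\qquad|\omega(\dot\psi_i^u(0),\dot\psi_i^s(0))|=1.$$

\begin{proposition}\label{p.identity}
If $z=\psi_i^u(a)=\psi_i^s(b)$ belongs to $\mathcal H_i$, then $|\omega(\dot\psi_i^u(a),\dot\psi_i^s(b))|=1$.
\end{proposition}
\begin{proof}
Drop the index $i$. The orbit of $z$ lies in a horseshoe containing $p$. In this horseshoe the segment $f^{-n}z,\dots,f^{n-1}z$ is shadowed by an orbit of period $2n$, at distances which are exponentially small in $n$. The bundle $E^u$ is H\"older on the horseshoe, so Lemma~\ref{l.exponent} gives
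$$\frac{|\dot\psi^u(\lambda^na)|}{|\dot\psi^u(\lambda^{-n}a)|}=\lambda^{-2n}\,\|Df^{2n}|_{E^u(f^{-n}z)}\|\longrightarrow1.$$
Hence $\dot\psi^u(\lambda^na)$ tends to $\dot\psi^u(0)$ up to sign. Also $\dot\psi^s(\lambda^{-n}b)\to\dot\psi^s(0)$. Since $f$ preserves $\omega$, the number $\omega(\dot\psi^u(\lambda^na),\dot\psi^s(\lambda^{-n}b))$ does not depend on $n$.
\end{proof}

A \emph{window} of $\psi_i^u$ with center $\tau$ and \emph{radius} $\rho$ is the path $t\mapsto\psi_i^u(\tau+\rho t)$, $t\in[-1,1]$. Its image by $f$ is the window with center $\lambda\tau$ and radius $\lambda\rho$.

\begin{corollary}\label{c.windows}
Suppose that windows $\gamma_k$ of $\psi_i^u$ converge in $C^{r_0}$ to a path which meets every leaf of a stable band. Then their radii converge to a positive finite limit.
\end{corollary}
\begin{proof}
By Lemma~\ref{l.sard} the limit meets some $\psi_j^s$ transversally, at parameters $(t,b)$. So $\gamma_k$ meets $\psi_j^s$ transversally at parameters $(t_k,b_k)\to(t,b)$. Lemma~\ref{l.dense} gives $j=i$. By Proposition~\ref{p.identity}, the radius of $\gamma_k$ equals $|\omega(\dot\gamma_k(t_k),\dot\psi_i^s(b_k))|$.
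\end{proof}

\subsection{Slow orbits}

It is shown in \cite{SPR} that $C^\infty$ surface diffeomorphisms with positive entropy are strongly positively recurrent, and that this implies exponential tails. Precisely, each ergodic m.m.e. $\mu$ has a Pesin block $\Lambda$ such that $\mu\{x:f^kx\notin\Lambda\text{ for }0\le k\le n\}$ decays exponentially in $n$. On $\Lambda$ we have $\|Df^k\|\ge C^{-1}e^{\chi k}$ for all $k\ge0$, with constants $C,\chi>0$.

\begin{lemma}\label{l.slow}
There is $c>0$ such that, for all large $n$,
$$m\{x:\|Df^k(x)\|\le e^{cn}\text{ for }0\le k\le n\}\le e^{-cn}.$$
\end{lemma}
\begin{proof}
Since $f$ preserves the area, $\|Df^k(x)^{-1}\|\asymp\|Df^k(x)\|$. So a point of this set satisfies $\|Df^{n-k}(f^kx)\|=O(e^{2cn})$. If $c<\chi/4$ and $n$ is large, it cannot visit $\Lambda$ before time $n/2$. Apply the tail estimate to $\mu_1,\dots,\mu_N$ and decrease $c$.
\end{proof}

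\begin{corollary}\label{c.hyp}
Every ergodic measure of $f$ is hyperbolic. In particular all periodic points are saddles, and each iterate of $f$ has finitely many fixed points.
\end{corollary}
\begin{proof}
Otherwise some ergodic measure has both exponents equal to zero. Let $x$ be a typical point and $\varepsilon<c/8$. For large $n$ we have $\|Df^k(x)^{\pm1}\|\le e^{\varepsilon n}$ for $0\le k\le n$. Use exponential charts along the orbit of $x$, composed with $Df^k(x)$. In these charts $f$ fixes $0$, and its derivative at $v$ is $\mathrm{Id}+O(e^{3\varepsilon n}|v|)$. On the ball $|v|\le e^{-4\varepsilon n}$, the first $n$ compositions therefore have derivative bounded by $2$. So this ball lies in the set of Lemma~\ref{l.slow}. Its area is of order $e^{-8\varepsilon n}$, a contradiction.
\end{proof}

\section{Saddle connections}\label{s.connections}

Call an unstable branch \emph{active} if it meets some $W^s(p_i)$ transversally. Define active stable branches symmetrically. The branches of the $p_i$ are active. A connection is never active, because two stable manifolds cannot be transverse. In this section we prove the converse.

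\begin{theorem}\label{t.dichotomy}
Every branch of a saddle is either active or a connection.
\end{theorem}

\subsection{Coordinates near a saddle}

Let an iterate $g$ of $f$ fix a saddle $q$ with positive eigenvalues. Birkhoff's normal form, together with the fact that formally conjugate hyperbolic germs are smoothly conjugate \cite[Section 6.6]{KH}, gives $C^\infty$ coordinates in which
\begin{equation}\label{e.normal}
g(X,Y)=\bigl(a(H)X,\ Y/a(H)\bigr),\qquad H:=XY,\quad a(0)>1.
\end{equation}
The axes cut a neighborhood of $q$ into four open \emph{quadrants}. When we work in one of them, we choose signs so that it is $\{X,Y>0\}$. With $t:=\log X/\log a(H)$, the map becomes $(t,H)\mapsto(t+1,H)$.

\subsection{Boundaries of invariant domains}

\begin{proposition}\label{p.boundary}
Let $g$ be an iterate of $f$. Let $C$ be a $g$-invariant continuum, not reduced to a point, on which every ergodic measure is periodic. If $U$ is a $g$-invariant component of $M\setminus C$, then $\partial U$ is a finite union of saddles and connections.
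\end{proposition}

\begin{proof}
We refer to \cite{Ma81,Ma82} for prime ends. Since $C$ is a non-trivial continuum, $U$ is the interior of a compact surface $\widehat U$ whose boundary circles consist of prime ends, and $g$ extends to $\widehat U$. We may replace $g$ by iterates. Fix a boundary circle $B$, which we may assume invariant, and a closed collar of $B$. Let $Z\subset\partial U$ be the set of limits in $M$ of the sequences of $U$ which tend to $B$. It is enough to describe $Z$.

A \emph{cross-cut} will be an open arc $\beta$ in the collar whose closure in $M$ is an arc with both endpoints in $C$. It cuts off an open disc $D(\beta)$ from the collar. We only use cross-cuts close to $C$. For these, $gD(\beta)=D(g\beta)$, and the area of $D(\beta)$ tends to zero as $\beta$ approaches $C$. Disjoint cross-cuts have disjoint or strictly nested discs. Since $g$ preserves the area,
\begin{equation}\label{e.discs}
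\beta\cap g^j\beta=\emptyset\quad\Longrightarrow\quad D(\beta)\cap D(g^j\beta)=\emptyset.
\end{equation}
Call a quadrant at a saddle \emph{free} if it is disjoint from $C$ near the saddle.

\medskip\noindent{\sc Step 1.} \emph{Let $z\in Z$ be fixed, with positive eigenvalues. If a local branch of $z$ meets the collar arbitrarily close to $z$, then it is disjoint from $C$, and the two adjacent quadrants are free.}

If the branch meets $C$, it does so in each fundamental domain, so it contains a cross-cut close to $z$. The forward or backward iterates of this cross-cut converge to $z$, and their discs have a fixed positive area. This is impossible. Hence a fundamental domain of the branch has a neighborhood disjoint from $C$. Every orbit which comes close to $z$ in an adjacent quadrant visits this neighborhood.

\medskip\noindent{\sc Step 2.} \emph{$B$ contains a periodic prime end.}

The compact invariant set $Z$ contains a periodic point $q$. We may assume it is fixed, with positive eigenvalues. Some quadrant $\Sigma$ at $q$ contains points of the collar arbitrarily close to $q$. If $\Sigma$ is free, a path in $\Sigma$ ending at $q$ defines a fixed prime end. So suppose that $\Sigma$ is not free, and that the rotation number $\alpha$ of $g$ on $B$ is irrational.

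Fix a large $n$. Take $y\in C\cap\Sigma$ very close to $q$, and then a point $x\in\Sigma$ of the collar still closer to $q$, with $H(x)<H(y)$ and $t(x)\neq t(y)\bmod1$. Draw the graph of a $1$-periodic function of $t$ through $x$ and $y$, with values in $[H(x),H(y)]$. Its part $J$ between $y$ and $g^ny$ is a simple arc close to $q$. It contains an iterate of $x$ between $y$ and $gy$, so it contains cross-cuts there. Among these choose $\beta$ such that $D(\beta)$ has the largest area. This is possible because only finitely many have area above a given positive bound.

The discs $D(g^j\beta)$, $0\le j<n$, are disjoint by \eqref{e.discs}. By maximality none of them lies in the disc of another cross-cut of $J$. Remove from the collar the closed discs of all the cross-cuts of $J$. What remains is an annulus disjoint from $J$. Its boundary contains the arcs $g^j\beta$, in the cyclic order of the points $j\alpha\bmod1$.

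For $j<k$, join $g^j\beta$ to $g^k\beta$ by an arc in this annulus and close it up along $J$. If $j<k<j'<k'$ and the pairs $\{j\alpha,k\alpha\}$, $\{j'\alpha,k'\alpha\}$ are linked, the two closed curves can be drawn so as to cross exactly once. Since $\alpha$ is irrational, for $n$ large there are as many such quadruples as we wish, occupying disjoint intervals of integers and disjoint intervals of the circle. They give disjoint pairs of curves, each pair with intersection number one. This contradicts the finiteness of the genus of $M$.

\medskip\noindent{\sc Step 3.} \emph{Each fixed prime end is defined by a free quadrant.}

By Step 2 we may assume that $g$ has fixed points in $B$. Let $e$ be one of them and let $z$ be a principal point of $e$. Thus $e$ is defined by a chain of cross-cuts $\beta_k\to z$. The discs $D(\beta_k)$ and $gD(\beta_k)$ intersect, so $\beta_k$ meets $g\beta_k$ by \eqref{e.discs}, and $z$ is fixed. The principal set is connected and $g$ has finitely many fixed points, so $z$ is the only principal point. Hence there is a path $\zeta\subset U$ which tends to $z$ in $M$ and to $e$ in $\widehat U$. Replace $g$ by $g^2$, which has the same fixed points in $B$. Then all these points $z$ have positive eigenvalues.

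The path $g\zeta$ also tends to $e$, so $\beta_k$ meets both $\zeta$ and $g\zeta$. This gives paths $\sigma_k\subset U$, converging to $z$ and to $e$, which join a point $w_k\in\zeta$ to $gw_k$. If $\zeta$ or the $\sigma_k$ meet the local branches arbitrarily close to $z$, the claim follows from Step 1. Otherwise we may assume that they all lie in one quadrant $\Sigma$. We show that $\Sigma$ is free.

Fix a large $k$. Suppose that $y\in C\cap\Sigma$ is close to $z$, with $H(y)<\min_{\sigma_k}H$. Take $l$ such that $\max_{\sigma_l}H<H(y)$. Consider the loop which follows $\zeta$ from $w_l$ to $w_k$, then $\sigma_k$, then $g\zeta$ back to $gw_l$, and then $\sigma_l$ backwards. It is a small loop in $U$ and $C$ is connected, so it has winding number zero around every point of $C$.

Modulo $t\mapsto t+1$, the two pieces along $\zeta$ cancel. The loop becomes the difference of two curves going once around the cylinder, one above $y$ and one below. So its winding numbers around the integer translates of $y$ add up to $\pm1$. A translate with non-zero winding number is close to $z$. It is therefore an iterate of $y$ and belongs to $C$, a contradiction.

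\medskip\noindent{\sc Step 4.} \emph{Conclusion.}

Using Step 1, enlarge the free quadrant at $z$ until it is bounded by branches contained in $C$. This happens because $z$ is not isolated in $C$. The resulting sector, with its two sides, is a neighborhood of $e$ in $\widehat U$. So the fixed prime ends are isolated, and near each of them $B$ consists of two branches. In an interval of $B$ between consecutive fixed points, all orbits go from one endpoint to the other. This interval is an unstable branch near the first endpoint and a stable branch near the second, so it is a connection. The set $Z$ is the union of these finitely many connections and their ends.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.dichotomy}]
By symmetry it is enough to consider an unstable branch $L$ which is not active. Let $g$ be an iterate preserving $L$, let $C:=\overline L$, and take $\varepsilon<\diam L$. By Lemmas~\ref{l.rect}(1) and~\ref{l.sard}, $L$ is disjoint from the open set $U_\varepsilon$, and so is $C$. By Lemma~\ref{l.rect}(2) and Corollary~\ref{c.hyp}, every ergodic measure on $C$ is periodic.

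Moreover $p_i\notin C$. Since $C$ is closed and invariant, each $W^u(p_i)$ lies in a $g$-invariant component of $M\setminus C$. The union of these $N$ manifolds is dense, so $C$ is the union of the boundaries of these components. By Proposition~\ref{p.boundary}, $L$ meets a connection. Two unstable branches which meet are equal.
\end{proof}

\section{Chains of saddles}\label{s.chains}

\subsection{Passages along a chain}

A quadrant is bounded by a stable branch, called \emph{incoming}, and an unstable branch, called \emph{outgoing}. If the outgoing branch is a connection, the \emph{successor} of the quadrant is the quadrant at the other end of the connection, on the same side. A \emph{chain} is a sequence $\Sigma_1,\dots,\Sigma_k$ of quadrants, at saddles $q_1,\dots,q_k$, in which each quadrant is the successor of the previous one. We set
$$\theta:=\sum_{l=1}^k\frac1{\kappa(q_l)}.$$

If an iterate of $f$ fixes a saddle and its branches, it does the same for every saddle joined to it by a connection. It has finitely many fixed points. Hence each quadrant belongs either to a cycle of successors or to a unique maximal chain. The first and last branches of a maximal chain are active by Theorem~\ref{t.dichotomy}.

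To study one chain, we pass to an iterate which fixes its saddles and branches. This does not change the product $\theta h$. Around each saddle take a small \emph{box} $\{|X|,|Y|\le b\}$ in the coordinates \eqref{e.normal}. An \emph{entry point} is a point $x\in\Sigma_1$ of the box, close to the incoming branch, such that $f^{-1}x$ is outside the box. Its \emph{depth} is $\delta:=X(x)$. If $\delta$ is small, the orbit of $x$ runs through $\Sigma_1,\dots,\Sigma_k$. Let $n(x)$ be the last time of its visit to the box in $\Sigma_k$. We call $x,\dots,f^{n(x)}x$ a \emph{passage}.

\begin{lemma}\label{l.passage}
For entry points $x$ of small depth $\delta$:
\begin{enumerate}
\item[(1)] $n(x)=\theta\log(1/\delta)+O(1)$, and $f^{n(x)}x$ is at distance $O(\delta)$ from a fixed fundamental domain of the last outgoing branch.
\item[(2)] For $0\le j\le n(x)$, the derivatives of each order of $f^j$ at $x$, with respect to the coordinates $(\log X,\log Y)$, are bounded independently of $x$ and $j$. In particular $\|Df^j(x)\|=O(1/\delta)$.
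\end{enumerate}
\end{lemma}
\begin{proof}
The transition from the exit of $\Sigma_l$ to the entrance of $\Sigma_{l+1}$ is a bounded iterate of $f$, which sends the axis $\{Y=0\}$ to the axis $\{X=0\}$. It has the form $(X,Y)\mapsto(Yu,v)$, with $u$ and $v$ smooth and positive. So it multiplies $H$ by a factor bounded above and below, and $H\asymp\delta$ in every box. The time spent in $\Sigma_l$ is $\log(1/\delta)/\kappa(q_l)+O(1)$. This gives (1).

Use the coordinates $(\xi_1,\xi_2)=(\log X,\log Y)$ in each quadrant. The transitions become $(\xi_1,\xi_2)\mapsto(\xi_2+\log u,\log v)$, and have bounded derivatives. Inside a box,
$$f^j(\xi_1,\xi_2)=\bigl(\xi_1+j\log a(H),\ \xi_2-j\log a(H)\bigr),\qquad H=e^{\xi_1+\xi_2}.$$
The derivatives of $j\log a(H)$ are $O(jH)=O(\delta\log(1/\delta))$. Finally, the maps from these coordinates to $M$ have bounded derivatives. We compose a bounded number of such maps, which gives (2).
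\end{proof}

The bound in (2) persists if we change the initial and final times by bounded amounts.

\begin{lemma}
There is no cycle of successors.
\end{lemma}
\begin{proof}
Let $c$ be given by Lemma~\ref{l.slow}. Going around a cycle many times produces a chain with $\theta>2/c$. Let $n:=\lfloor(2/c)\log(1/\delta)\rfloor$. For small $\delta$, the entry points of depth in $[\delta,2\delta]$ satisfy $n\le n(x)$, hence $\|Df^j(x)\|=O(1/\delta)\le e^{cn}$ for $j\le n$. They fill a set of area $\asymp\delta$. By Lemma~\ref{l.slow} this area is $O(\delta^2)$, a contradiction.
\end{proof}

\begin{lemma}\label{l.stretch}
For each maximal chain there is $R>0$ with the following property. Let $x_k$ be entry points of depths $\delta_k\to0$. Let $\gamma_k$ be paths through $x_k$, with diameters tending to zero, on which $\max|\log(X/\delta_k)|=R$. Then any uniform limit of the paths $f^{n(x_k)}\circ\gamma_k$ meets every leaf of some stable band.
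\end{lemma}
\begin{proof}
Each point $y$ of $\gamma_k$ is within one iterate of an entry point. By Lemma~\ref{l.passage}(1), it reaches the exit at time $n(x_k)+\theta\log(\delta_k/X(y))+O(1)$, where the error does not depend on $R$. So the limit is a path in the last outgoing branch which covers at least $\theta R-O(1)$ fundamental domains. This branch is active. Hence it crosses some $W^s(p_j)$ transversally in each fundamental domain, and it also crosses the nearby bands. It suffices to take $R$ large.
\end{proof}

\subsection{The sum rule and the graph of connections}

\begin{proposition}\label{p.sum}
Every maximal chain satisfies $\displaystyle\sum_{l=1}^k\frac1{\kappa(q_l)}=\frac1h$.
\end{proposition}
\begin{proof}
Some $W^u(p_i)$ crosses the first incoming branch transversally. Adjusting $b$, we may assume that it does so at a point with $b/a(0)<Y<b$. Near this point, the arc of $W^u(p_i)$ on which $\delta\le X\le e^R\delta$ is a window $\gamma_\delta$ of radius $\asymp\delta$. The functions $\log X\circ\gamma_\delta$ and $\log Y\circ\gamma_\delta$ have derivatives bounded uniformly in $\delta$.

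Let $n$ be the passage time of its point of depth $\delta$. By Lemma~\ref{l.passage}(2), the windows $f^n\circ\gamma_\delta$ have a subsequence converging in $C^{r_0}$ as $\delta\to0$. By Lemma~\ref{l.stretch} and Corollary~\ref{c.windows}, their radii converge to a positive finite limit. So $\lambda^n\delta\asymp1$ along this subsequence. Comparing with Lemma~\ref{l.passage}(1) gives $\theta h=1$.
\end{proof}

Let $\Gamma$ be the graph formed by all the connections and their endpoints.

\begin{proposition}\label{p.graph}
The graph $\Gamma$ is finite, and each vertex has valence at least two. For each $\varepsilon>0$, every ergodic measure is carried either by the vertices of $\Gamma$ or by $U_\varepsilon$.
\end{proposition}
\begin{proof}
A vertex $q$ occurs in a maximal chain of length at least two, so $\kappa(q)>h$ by Proposition~\ref{p.sum}. By the same proposition, no quadrant at $q$ is a maximal chain by itself. So each of its four quadrants is bounded by a connection, and the valence is at least two.

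The vertices of a component of the graph are fixed by a common iterate. So each component is finite, and it contains a simple closed curve. If $M$ has genus $\mathsf g$, then $n$ disjoint simple closed curves cut it into at least $n-\mathsf g+1$ regions. The manifolds $W^u(p_i)$ are connected, they avoid $\Gamma$, and their union is dense. So each region contains one of them, and $\Gamma$ has at most $N+\mathsf g-1$ components.

Let $q$ be a saddle which is not a vertex. Its four branches are active. By the inclination lemma and Lemma~\ref{l.dense}, they cross the invariant manifolds of one and the same $p_i$. These manifolds then accumulate on the local manifolds of $q$ from both sides, so $q\in U_\varepsilon$. Non-atomic measures are covered by Lemma~\ref{l.rect}(2) and Corollary~\ref{c.hyp}.
\end{proof}

From now on, $f$ fixes each vertex of $\Gamma$ with positive eigenvalues, and we only consider the maximal chains of quadrants at these vertices. By Lemma~\ref{l.passage} and Proposition~\ref{p.sum}, their entry points satisfy
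\begin{equation}\label{e.depth}
\delta\asymp\lambda^{-n(x)}.
\end{equation}

\section{Uniform bounds for the invariant manifolds}\label{s.bounds}

\begin{theorem}\label{t.bounds}
Let $\psi$ be one of the maps $\psi_i^u$ or $\psi_i^s$. For every compact set $E\subset M\setminus\Gamma$ and every $r\ge1$,
$$\sup\{|\psi^{(r)}(\tau)|:\psi(\tau)\in E\}<\infty.$$
\end{theorem}

By symmetry we treat $\psi=\psi_i^u$.

\subsection{The radius of regularity}

We bound all the derivatives up to order $r$, so we may assume $r>r_0$ and $\|Df\|<\lambda^r$. For a path $\gamma$ on $[-1,1]$, set $\|\gamma\|:=\max_{1\le s\le r}\sup|\gamma^{(s)}|$. The Landau--Kolmogorov inequality gives a constant $C_r$ such that
\begin{equation}\label{e.LK}
\|\gamma\|\le C_r\bigl(\diam\gamma+\sup|\gamma^{(r)}|\bigr).
\end{equation}
Passing to an iterate does not change $\psi$. So we may assume
\begin{equation}\label{e.iterate}
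\lambda\ge16,\qquad4C_r\|Df\|\,(2/\lambda)^r\le1.
\end{equation}
Extend $f$ to a neighborhood of $M$ by composing with the nearest point projection. By the chain rule, $(f\circ\gamma)^{(r)}=Df\cdot\gamma^{(r)}+O(\|\gamma\|^2)$ when $\|\gamma\|\le1$. So we can fix $\eta\in(0,1]$ such that
\begin{equation}\label{e.eta}
\|\gamma\|\le\eta\quad\Longrightarrow\quad\sup|(f\circ\gamma)^{(r)}|\le2\|Df\|\,\eta.
\end{equation}

Let $\rho(\tau)$ be the largest $\rho\le1$ such that the window with center $\tau$ and radius $\rho$ has norm at most $\eta$. We must bound $\rho(\tau)$ from below when $\psi(\tau)\in E$. Multiplying the radius of a window by $s\le1$ multiplies its norm by at most $s$. So there is $A\ge1$ such that
\begin{equation}\label{e.any}
\rho(\lambda\tau)\ge\rho(\tau)/A\qquad\text{for all }\tau.
\end{equation}
The next two lemmas show that a small radius grows, both in the rectangles and along the passages.

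\subsection{Growth of the radius}

Put $\varepsilon:=\eta/(2C_r)$.

\begin{lemma}\label{l.gain1}
For each compact set $G\subset U_\varepsilon$ there is $c>0$ such that
$$\psi(\lambda\tau)\in G\quad\Longrightarrow\quad\rho(\lambda\tau)\ge\min\{c,2\rho(\tau)\}.$$
\end{lemma}
\begin{proof}
Let $c\le1$, and let $\gamma$ be the window with center $\lambda\tau$ and radius $\min\{c,2\rho(\tau)\}$. It is obtained from the window with center $\tau$ and radius $\rho(\tau)$ by applying $f$ and rescaling the parameter by a factor at most $2/\lambda$. So $\|\gamma\|$ is bounded independently of $c$ and $\tau$. By \eqref{e.iterate} and \eqref{e.eta}, $\sup|\gamma^{(r)}|\le\eta/(2C_r)$.

Write $G$ as a finite union of compact subsets of rectangles of diameter less than $\varepsilon$. We claim that, if $c$ is small, $\gamma$ stays in the rectangle corresponding to its center. Otherwise Lemma~\ref{l.rect}(1) gives windows of bounded norm, with radii tending to zero, which meet every leaf of a fixed band. A subsequence converges in $C^{r_0}$, contradicting Corollary~\ref{c.windows}.

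So $\diam\gamma<\varepsilon$, and \eqref{e.LK} gives $\|\gamma\|\le\eta$.
\end{proof}

\begin{lemma}\label{l.gain2}
Fix the size of the boxes. There are $\delta_0,c>0$ such that, if $\psi(\tau)$ is an entry point of depth $\delta<\delta_0$ and passage time $n$, then
$$\rho(\lambda^n\tau)\ge\min\{c,2^n\rho(\tau)\}.$$
\end{lemma}
\begin{proof}
All bounds in this proof are independent of $\tau$ and $\delta$. The window with center $\tau$ and radius $\rho_1:=\delta^{1/r}\rho(\tau)$ has norm $O(\delta^{1/r})$. Along it, the $r$-th derivative of $X$ is $O(\delta)$.

Let $R$ be given by Lemma~\ref{l.stretch}. Let $\rho_2\le\rho_1$ be the largest radius for which $|\log(X/\delta)|\le R$ on the window, and let $\gamma$ be the window of radius $\rho_2$. The function $(X\circ\gamma)/\delta$ takes values in $[e^{-R},e^R]$ and has bounded $r$-th derivative. By \eqref{e.LK}, all its derivatives up to order $r$ are bounded. The same then holds for $\log X\circ\gamma$, and it clearly holds for $\log Y\circ\gamma$. Lemma~\ref{l.passage}(2) shows that $\|f^n\circ\gamma\|$ is bounded. So for some constant $c_1>0$,
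$$\rho(\lambda^n\tau)\ge\min\{1,c_1\lambda^n\rho_2\}.$$

Suppose that $\rho_2=\rho_1$. By \eqref{e.depth}, and because $r\ge2$ and $\lambda\ge16$,
$$c_1\lambda^n\rho_2=c_1\lambda^n\delta^{1/r}\rho(\tau)\ge\mathrm{const}\cdot4^n\rho(\tau).$$
This is at least $2^n\rho(\tau)$ when $\delta_0$ is small.

Suppose that $\rho_2<\rho_1$. Then $\max|\log(X/\delta)|=R$ on $\gamma$. If the radii $\lambda^n\rho_2$ of the windows $f^n\circ\gamma$ could tend to zero as $\delta\to0$, a $C^{r_0}$-convergent subsequence would contradict Lemma~\ref{l.stretch} and Corollary~\ref{c.windows}. So these radii are bounded below when $\delta_0$ is small.
\end{proof}

\subsection{Proof of Theorem~\ref{t.bounds}}

Add $p_i$ to $E$. Choose the boxes so small that they are pairwise disjoint, avoid $E$, and meet $\Gamma$ only along their axes. Take $\delta_0$ as in Lemma~\ref{l.gain2}, and call a passage \emph{deep} if its depth is less than $\delta_0$. After decreasing $\delta_0$, deep passages avoid $E$ and visit the boxes only in the quadrants of their own chain. Each quadrant occurs exactly once in exactly one maximal chain, so two deep passages of an orbit do not overlap.

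Choose an open neighborhood $V$ of the vertices so small that each of its points lies either on a local axis or in a deep passage, strictly after the entry point. If $\Gamma$ is empty, take $V=\emptyset$.

Fix $\alpha>0$ with $(2A)^\alpha\le2$. Let $G_k$ be compact subsets of $U_\varepsilon$ whose interiors increase to $U_\varepsilon$, and set $F_k:=M\setminus(V\cup\operatorname{int}G_k)$. By Proposition~\ref{p.graph}, $\nu(F_k)$ decreases to zero for every invariant probability measure $\nu$. These are upper semi-continuous functions of $\nu$, so the convergence is uniform by Dini's theorem. Fix $k$ with $\sup_\nu\nu(F_k)<\alpha$. Since $F_k$ is closed, taking limits of empirical measures gives $n_0$ such that
\begin{equation}\label{e.frequency}
\text{any orbit segment of length $n$ has at most $\alpha n+n_0$ points in $F_k$.}
\end{equation}
Let $c$ be smaller than $\inf_{[-1,1]}\rho$, and small enough for Lemma~\ref{l.gain1} with $G=G_k$ and for Lemma~\ref{l.gain2}.

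Now suppose $\psi(\tau)\in E$, and consider the backward orbit $\psi(\lambda^j\tau)$, $j\le0$. It converges to $p_i$ and does not meet the axes of the boxes. Cut the time interval $(-\infty,0]$ into deep passages and single steps. No single step ends in $V$.

We have $\rho(\lambda^j\tau)\ge c$ for very negative $j$. Let $-n$ be the last endpoint of a piece at which this holds. At the end of each later piece the radius is less than $c$. So, by Lemmas~\ref{l.gain1} and~\ref{l.gain2}, a piece of duration $d$ multiplies the radius by at least $2^d$, unless it is a single step ending in $F_k$. For those steps we use \eqref{e.any}. With \eqref{e.frequency} we get
$$\rho(\tau)\ge c\,2^n(2A)^{-\alpha n-n_0}\ge c\,(2A)^{-n_0}.$$
This bound does not depend on $\tau$. \qed

\section{The flat structure}\label{s.flat}

\subsection{Two continuous vector fields}

At a point $z=\psi_i^u(a)=\psi_i^s(b)$ of $\mathcal H_i$, set $e^u(z):=\pm\dot\psi_i^u(a)$ and $e^s(z):=\pm\dot\psi_i^s(b)$, with signs chosen so that $\omega(e^u,e^s)=1$. The pair is defined up to a common sign.

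\begin{lemma}\label{l.fields}
The sets $K_i\setminus\Gamma$ are the components of $M\setminus\Gamma$. The pair $\pm(e^u,e^s)$ extends continuously to $M\setminus\Gamma$, and
\begin{equation}\label{e.equiv}
Df\,(e^u,e^s)=\pm(\lambda e^u,\lambda^{-1}e^s)\circ f.
\end{equation}
\end{lemma}
\begin{proof}
Let $x\in K_i\setminus\Gamma$. By Theorem~\ref{t.bounds}, through each $z\in\mathcal H_i$ close to $x$ pass arcs of $\psi_i^u$ and $\psi_i^s$ of a fixed parameter length, with uniformly bounded derivatives. By Proposition~\ref{p.identity}, their speeds and their angle at $z$ are bounded below.

Let $z,z'\in\mathcal H_i$ tend to $x$. Their unstable arcs have definite length and bounded curvature, and they cannot cross transversally. So the angle between their directions tends to zero. The same holds for the stable arcs. The unstable arc of $z$ therefore meets the stable arc of $z'$ transversally, at a point close to both. Proposition~\ref{p.identity} at this point gives $|\omega(e^u(z),e^s(z'))|\to1$. Hence $e^s(z')=\pm e^s(z)+o(1)$, and likewise for $e^u$. So the pair extends continuously to $K_i\setminus\Gamma$. Equation \eqref{e.equiv} holds on $\mathcal H_i$, and it extends by continuity.

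Taking limits of the arcs, we find two transverse $C^1$ curves in $K_i$ through each point of $K_i\setminus\Gamma$. This forces $K_i\setminus\Gamma$ to be open. Indeed, suppose that $w\notin K_i$ is close to $x$, and let $x'$ be a point of $K_i$ nearest to $w$. One of the two curves through $x'$ would come closer to $w$, which is absurd.

So $K_i\setminus\Gamma$ is open and closed in $M\setminus\Gamma$. It is connected, since $W^u(p_i)$ is dense in it. Distinct indices give distinct sets by Theorem~\ref{t.BCS}.
\end{proof}

\subsection{Flat charts}

\begin{proposition}\label{p.charts}
Each point of $M\setminus\Gamma$ has $C^\infty$ local coordinates $(x,y)$ in which $e^u=\partial_x$ and $e^s=\partial_y$.
\end{proposition}
\begin{proof}
The backward orbit of $m$-almost every point returns infinitely often to a compact subset of $M\setminus\Gamma$. Along these times $|Df^{-n}e^u|\asymp\lambda^{-n}$, so $e^u$ spans the Oseledets unstable line. A typical unstable manifold avoids $\Gamma$. It is tangent to $e^u$ almost everywhere, hence everywhere. Parametrize it by the time of $e^u$. By \eqref{e.equiv} and recurrence, this time is infinite in both directions.

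The unstable conditional measures of $m$ have densities $\varrho$ with respect to length, given by \cite[Corollary 6.1.4]{LY}:
$$\frac{\varrho(w)}{\varrho(z)}=\lim_{n\to\infty}\frac{\|Df^{-n}|_{E^u(w)}\|}{\|Df^{-n}|_{E^u(z)}\|}.$$
Evaluating the limit along the return times and using \eqref{e.equiv}, we get $|e^u(z)|/|e^u(w)|$. So the conditional measures are proportional to the time of $e^u$.

Work in a small square in which $e^u$ is nearly horizontal. Each typical plaque is an integral curve of $e^u$ which runs until it leaves the square. Integrating along the plaques gives $\int d\phi(e^u)\,\omega=0$ for every smooth function $\phi$ supported in the square. This means that the continuous form $\omega(e^u,\cdot)$ is closed in the sense of distributions. So it equals $dy$ for a $C^1$ function $y$. In the same way $\omega(\cdot,e^s)=dx$. Then $(x,y)$ are $C^1$ coordinates with $e^u=\partial_x$ and $e^s=\partial_y$.

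Let $\Phi$ be the inverse chart. On a dense set of horizontal lines, namely those through $\mathcal H_i$, it coincides with $\psi_i^u(\pm x+\mathrm{const})$. By Theorem~\ref{t.bounds} and continuity, $\partial_x^r\Phi$ is locally bounded for every $r$. The same holds for $\partial_y^r\Phi$. The operators $\partial_x^{2r}+\partial_y^{2r}$ are elliptic, so $\Phi$ is $C^\infty$.
\end{proof}

The changes between these charts are of the form $v\mapsto\pm v+\mathrm{const}$. In them $\omega=dx\wedge dy$ and $Df=\pm\diag(\lambda,\lambda^{-1})$.

\subsection{The ends are cone points}

\begin{proposition}\label{p.ends}
Each of the finitely many ends of $M\setminus\Gamma$ is isometric to a punctured neighborhood of a cone point of angle $k\pi$, for some $k\ge1$.
\end{proposition}
\begin{proof}
Consider a maximal chain, with first branch $L^s$ and last branch $L^u$. These branches avoid $\Gamma$. The branch $L^s$ also avoids the manifolds $W^s(p_i)$, which form a dense set of vertical lines. So $L^s$ is vertical. Similarly $L^u$ is horizontal.

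A segment of $L^s$, the connections of the chain and a segment of $L^u$ form a curve. Let $W$ be a thin strip along this curve, on the side of the quadrants. We include the two segments in $W$, but no point of $\Gamma$. Since $W$ is simply connected, the flat charts continue to a developing map $D:W\to\R^2$. Near the curve, $D\circ f=T\circ D$ for one affine map $T$. Put the origin at the fixed point of $T$. Since $f$ preserves the orientation of $L^s$, we have $T=\diag(\lambda,\lambda^{-1})$. The two segments develop into $T$-invariant lines and contain no fixed point. So they develop into the vertical and horizontal axes, minus the origin.

The map $D$ is a diffeomorphism near each compact piece of $L^s$. So, up to reflections, it sends the entry points of small depth into $\{x,y>0\}$, to points on distinct $T$-orbits. Every orbit with $xy$ small is obtained. It follows that $D$ is injective on the union of the corresponding passages. These passages begin and end close to compact segments of the axes which do not contain the origin. So their image contains a small square $(0,s)^2$.

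A point of such a passage is close to $\Gamma$ exactly when it is many iterates away from both ends, that is, when its image is close to the origin. Thus $D$ identifies a one-sided neighborhood of the chain with a neighborhood of the corner of a flat quadrant.

There are no cycles of successors. So going around an end of $M\setminus\Gamma$, we meet a cyclic sequence of maximal chains. Consecutive chains share, alternately, their first and their last branch. The end is therefore made of an even number of flat quadrants, glued cyclically along their sides.
\end{proof}

\section{Proof of the main theorems}\label{s.proofs}

\noindent{\bf Main Theorem.}
Assume (1). The graph $\Gamma$ of all connections is the same for $f$ and for its iterates, so it is $f$-invariant. It is finite, with valences at least two, by Proposition~\ref{p.graph}. Propositions~\ref{p.charts} and~\ref{p.ends} prove (2) for some iterate $f^k$, the surface $S$ being obtained by adding one point at each end of $M\setminus\Gamma$.

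We return to $f$. The line fields spanned by $e^u$ and $e^s$ are continuous and agree almost everywhere with the Oseledets lines, so $f$ preserves them. Write $Df\,e^u=\pm\chi\cdot e^u\circ f$ with $\chi>0$. The function $\chi$ is continuous. It is $f^k$-invariant, because $f$ commutes with $f^k$. By ergodicity it is constant on each component of $M\setminus\Gamma$. Its geometric mean along a cycle of components is $\lambda=e^{\htop(f)}$. So we can multiply $e^u$ by a constant on each component, and $e^s$ by the inverse constant, to obtain $\chi\equiv\lambda$. This gives (2) for $f$.

Conversely, assume (2), with dilatation $\lambda$. An ergodic measure is either carried by the vertices of $\Gamma$, and has zero entropy, or carried by $M\setminus\Gamma$. In the second case, recurrence to compact subsets of $M\setminus\Gamma$ shows that its exponents are $\pm\log\lambda$. Ruelle's inequality gives $\htop(f)\le\log\lambda$, and Pesin's formula gives $h(f,m)=\log\lambda$. \qed

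\medskip\noindent{\bf Corollary~\ref{c.low}.}
Assume $h(f,m)=\htop(f)$, and let $k_j\pi$ be the cone angles. The Gauss--Bonnet formula gives $\chi(S)=\sum_j(1-k_j/2)$ for the Euler characteristic. Hence
$$\chi(M)=\chi(\Gamma)+\chi(S\setminus P)=\chi(\Gamma)-\frac12\sum_jk_j.$$
All valences are at least two, so $\chi(\Gamma)\le0$. If $\Gamma\neq\emptyset$, then $P\ne\emptyset$ and $\chi(M)<0$. If $\Gamma=\emptyset$, then $M$ is a flat torus and $f$ is affine with hyperbolic linear part. It has a fixed point, so it is linear for a suitable origin.

Conversely, a smooth conjugacy to a hyperbolic automorphism sends $m$ to an absolutely continuous invariant measure. This is the Haar measure, which is a m.m.e. \qed

\medskip\noindent{\bf Corollary~\ref{c.isotopy}.}
We may assume $\Gamma\neq\emptyset$, the linear case being classical. Cut $M$ along the boundary of a regular neighborhood of $\Gamma$. By the computation above, applied to each component, every piece has non-positive Euler characteristic. So no cutting curve bounds a disc, and the components of $M\setminus\Gamma$ are incompressible.

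The isotopy class of $f$ therefore has pseudo-Anosov components, with dilatation $\lambda=e^{\htop(f)}$ per iterate. By Thurston's theory \cite{FLP}, every homeomorphism in this class has entropy at least $\log\lambda$, and a power of $\lambda$ is an algebraic integer. So $\lambda$ is one too. \qed

\medskip\noindent{\bf Theorem~\ref{t.examples}.}
Let $\mathsf g\ge2$. Take an automorphism $A$ of the torus with eigenvalues $e^{\pm h}$, $h>0$, and at least $2\mathsf g-2$ fixed points. Near a fixed point, write the eigen-coordinates as $x=\sqrt{2\varrho}\cos\vartheta$, $y=\sqrt{2\varrho}\sin\vartheta$. Then the area form is $d\varrho\wedge d\vartheta$, and $A$ is the time-one map of the Hamiltonian
$$hxy=h\varrho\sin2\vartheta.$$
Both expressions are analytic for all real $\varrho$, and both are invariant under $(\varrho,\vartheta)\mapsto(-\varrho,-\vartheta)$.

Remove $2\mathsf g-2$ fixed points and group them in pairs. For each pair, glue in an annulus $(-s,s)\times\R/2\pi\mathbb Z$ as follows. For $\varrho>0$, the point $(\varrho,\vartheta)$ is identified with the point having these coordinates near the first puncture. For $\varrho<0$, it is identified with the point having coordinates $(-\varrho,-\vartheta)$ near the second.

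We obtain a closed oriented analytic surface of genus $\mathsf g$. The area form extends analytically to it. So does $A$, as the time-one map of the same Hamiltonian near each added circle $\{\varrho=0\}$. On such a circle the flow is $\dot\vartheta=-h\sin2\vartheta$. So the circle consists of four connections and four saddles of exponent $2h$, in agreement with Proposition~\ref{p.sum}.

The added circles have zero area and carry only measures of zero entropy. On their complement the map is $A$. So the area is Bernoulli, with entropy $h$, and it is the unique m.m.e. \qed

\end{document}
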